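\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Cal}{\mathcal C}
\newcommand{\QF}{\mathcal{QF}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title[Sharp uniqueness and continuous families]{Sharp uniqueness and continuous families of solutions for the asymptotic Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a minimal surface in $\HH^3$ with principal curvatures in $[-1,1]$, asymptotic to an arbitrary Jordan curve, is the only minimal surface asymptotic to that curve. This removes the finite width hypothesis from a theorem of Huang, Lowe and Seppi. The constant $1$ is optimal. The result holds in every codimension, and also for submanifolds of dimension three.

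We also disprove the folklore conjecture that no Jordan curve at infinity bounds a one-parameter family of minimal surfaces. For a nonempty open set of quasi-Fuchsian groups, the limit set bounds a family of stable minimal disks that foliates an open subset of $\HH^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Lambda$ be a Jordan curve in $\Sph^2_\infty=\partial_\infty\HH^3$. The asymptotic Plateau problem concerns the minimal surfaces $\Sigma\subset\HH^3$ that span $\Lambda$, meaning that their set $\partial_\infty\Sigma$ of accumulation points at infinity is $\Lambda$. A solution always exists, and there may be several \cite{And83,HW15}. Huang, Lowe and Seppi \cite{HLS} gave a curvature criterion for uniqueness, as well as a curve with uncountably many solutions. Their work leaves two questions open:
\begin{itemize}
\item Does a bound of $1$ on the principal curvatures of one solution imply uniqueness by itself?
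\item Can a Jordan curve span a continuous family of minimal surfaces?
\end{itemize}
We answer both in the affirmative.

\subsection{Uniqueness via curvature conditions}

Following \cite{HLS}, we say that a submanifold of $\HH^n$ has \emph{weakly small curvature} if its second fundamental form satisfies $|A(v,v)|\le1$ for all unit vectors $v$. It has \emph{strongly small curvature} if this holds with some constant less than $1$.

Uniqueness under such conditions goes back to Uhlenbeck \cite{Uhl83}, for closed surfaces in almost-Fuchsian manifolds. For the asymptotic problem, strongly small curvature implies uniqueness in every dimension and codimension, by \cite{Jia21}, \cite[Theorem 5.1]{HLS} and Bronstein \cite{Bro23}. In the borderline case, \cite[Theorem 1.3]{HLS} gives uniqueness in $\HH^3$ provided that $\Lambda$ has \emph{finite width}. This means that the convex hull $\Cal(\Lambda)$ lies within bounded distance of each of its two boundary surfaces. Our first result needs no condition on the curve.

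\begin{theorem}\label{thm:main}
Let $\Lambda\subset\Sph^2_\infty$ be a Jordan curve spanned by a complete connected minimal surface $\Sigma$ of weakly small curvature. Then $\Sigma$ is the only properly immersed minimal surface in $\HH^3$ spanning $\Lambda$, and it is area-minimizing.
\end{theorem}

This is a special case of the following statement.

\begin{theorem}\label{thm:general}
Let $\Sigma\subset\HH^n$ be a complete connected minimal submanifold of weakly small curvature and of dimension $k$, where $2\le k<n$. Let $\Lambda=\partial_\infty\Sigma$, and assume one of the following:
\begin{enumerate}
\item[(i)] $k=2$ and $\Lambda$ is a Jordan curve;
\item[(ii)] $k=3$;
\item[(iii)] $k\ge4$ and the induced metric of $\Sigma$ is Gromov hyperbolic;
\item[(iv)] $\Cal(\Lambda)$ lies within bounded distance of $\Sigma$.
\end{enumerate}
Then $\Sigma$ is the only properly immersed minimal $k$-submanifold whose asymptotic boundary is contained in $\Lambda$. More generally, it is the support of every nonzero stationary $k$-varifold with this property. Moreover, $\Sigma$ is area-minimizing.
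\end{theorem}

For a hypersurface spanning a topological sphere, finite width implies (iv) \cite[\S4.3 and \S5.1]{HLS}. Thus \cite[Theorem 1.3]{HLS} holds in all dimensions, an extension that was left open there. We do not know whether any additional hypothesis is needed when $k\ge4$. In (i) the hypothesis on $\Lambda$ cannot be omitted (Remark \ref{rem:catenoid}), and the curvature bound cannot be relaxed:

\begin{theorem}\label{thm:sharp}
For every $\epsilon>0$ there is a quasicircle in $\Sph^2_\infty$ spanning two distinct properly embedded minimal disks with principal curvatures in $[-1-\epsilon,1+\epsilon]$.
\end{theorem}

The proofs in \cite{HLS,Bro23} start from the fact that a competitor $W$ stays within bounded distance of $\Sigma$. Without finite width, the convex hull does not give this bound, and we argue as follows. Seen from points of $W$ farther and farther from $\Sigma$, the submanifold $\Sigma$ collapses onto a curve in the light cone. An integral along this curve provides a barrier, which shows that the curve spans nothing unless it closes up into a round circle. If this happens at all distant points of $W$, then $k=2$ and $\Sigma$ contains a horocycle. In that case $\Lambda$ is not a Jordan curve.

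\subsection{Continuous non-uniqueness}

According to a folklore conjecture recorded in \cite[\S1.3]{HLS}, no Jordan curve in $\Sph^2_\infty$ spans a one-parameter family of minimal surfaces. Two finiteness theorems point in this direction. A quasi-Fuchsian manifold contains only finitely many stable minimal surfaces isotopic to the fiber \cite{And83}, and a generic $C^{3,\alpha}$ curve spans only finitely many minimal surfaces of each genus \cite{AM10}. In the other direction, \cite[Theorem 1.5]{HLS} gives a quasicircle spanning uncountably many stable minimal disks. These are indexed by binary sequences and do not contradict the conjecture. We show that the conjecture is false, even for pairwise disjoint stable disks.

Let $\QF_g$ be the space of marked quasi-Fuchsian manifolds with closed fiber of genus $g$.

\begin{theorem}\label{thm:family}
There are $g\ge2$ and a nonempty open set $\mathcal U\subset\QF_g$ with the following property. For every $\HH^3/\Gamma\in\mathcal U$ there is a proper, locally bi-Lipschitz embedding $\R^2\times[0,1]\to\HH^3$ that maps each $\R^2\times\{t\}$ onto a smooth stable minimal disk spanning the limit set of $\Gamma$.
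\end{theorem}

The reason is that surface groups are not amenable. A closed stable minimal surface with a Jacobi field lifts to a \emph{strictly} stable disk, so a comparison principle holds near the lift. A small deformation of the manifold produces two nearby closed minimal surfaces, and the comparison principle lets us interpolate between their lifts. The intermediate disks need not be $\Gamma$-invariant, so the theorem does not bear on the conjectures of Anderson and of Hass and Thurston about families of closed surfaces. We do not claim that the disks are area-minimizing in $\HH^3$.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:cone} studies curves in the light cone and constructs the barrier. Theorem \ref{thm:general} is proved in Section \ref{sec:unique}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}. Section \ref{sec:family}, which is independent of the others, proves Theorem \ref{thm:family}.

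\section{Preliminaries}\label{sec:prelim}

We use the hyperboloid model $\HH^n\subset\R^{n,1}$, with metric $h$ and base point $o$. We write $x\cdot y=-\langle x,y\rangle$, so that $x\cdot y=\cosh d(x,y)$ on $\HH^n$. The restriction $F$ of a linear form to $\HH^n$ satisfies $\Hess F=Fh$. A vector is \emph{future causal} if it lies in the closed future cone. If $v,w$ are future causal and $z$ is future timelike, then
\begin{equation}\label{eq:causal}
0\le (v\cdot w)(z\cdot z)\le2(v\cdot z)(w\cdot z),
\end{equation}
as one sees by taking $z=o$.

\subsection{Minimal sets}

We use White's $(k,0)$-subsets \cite{Whi16}, in the following form.

\begin{definition}
A closed set $W\subset\HH^n$ is \emph{$k$-minimal} if, whenever $F$ is $C^2$ near $y\in W$ and $F|_W$ has a local maximum at $y$, there is a $k$-plane $P\subset\ker dF_y$ with $\tr_P\Hess F\le0$.
\end{definition}

A properly immersed minimal $k$-submanifold is $k$-minimal: take for $P$ a tangent plane. The support of a stationary $k$-varifold is also $k$-minimal, by \cite{Whi10,Whi16}. (White's formulation omits the condition $P\subset\ker dF$, which is recovered by applying it to $e^{aF}$ and letting $a\to\infty$.) Local Hausdorff limits of $k$-minimal sets are $k$-minimal, since subtracting $d(\cdot,y)^4$ makes a maximum strict.

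\begin{lem}\label{lem:sets}
Let $W$ be a nonempty $k$-minimal set.
\begin{enumerate}
\item If $\partial_\infty W$ is contained in a closed set $\Lambda$, then $W\subset\Cal(\Lambda)$.
\item If $W$ is contained in a connected properly embedded submanifold $Q$ with $\dim Q\le k$, then $\dim Q=k$ and $W=Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A linear form that is negative on the null rays representing $\Lambda$ tends to $-\infty$ at infinity in $W$. It has no positive maximum on $W$, so it is nonpositive there. The half-spaces so obtained have intersection $\Cal(\Lambda)$.

(2) Suppose not. Then there are $y\in W$ and a smooth function $G$ such that $G|_W$ has a local maximum at $y$ and no $k$-plane in $\ker dG_y$ is tangent to $Q$. Indeed, if $\dim Q<k$ take $G=0$, and otherwise use a small ball of $Q\setminus W$ whose boundary touches $W$. For large $b$, the function $G+b\,d(\cdot,Q)^2$ violates the definition.
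\end{proof}

\subsection{Geodesics of a submanifold of weakly small curvature}

Until the end of Section \ref{sec:unique}, $\Sigma$ is a complete connected minimal $k$-submanifold of weakly small curvature, with $2\le k<n$, and $\Lambda=\partial_\infty\Sigma$. Geodesics have unit speed. Along a geodesic $c$ of $\Sigma$, the vector
\[
c''=c+A(c',c')\in\R^{n,1}
\]
is future causal, and $c\cdot c''=1$. The next lemma quantifies a classical observation on curves of curvature at most $1$; compare \cite{Eps86} and \cite[Appendix A]{HLS}.

\begin{lem}\label{lem:ode}
Let $c$ be a geodesic of $\Sigma$, let $y\in\HH^n$, and put $f=c\cdot y$. Then
\begin{equation}\label{eq:ode}
2ff''\ge1+f'^2,\qquad\text{that is,}\qquad(\sqrt f\,)''\ge\tfrac14f^{-3/2},
\end{equation}
and $\int ds/f\le2\pi$. If $f$ attains its minimum $m$ at $s=0$, possibly an endpoint, then for $R\ge1$
\begin{equation}\label{eq:tail}
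f(s)\ge m+\frac{s^2}{4m},\qquad\int_{\{\pm s\ge0,\ f\ge Rm\}}\frac{ds}f\le\frac\pi{\sqrt R}.
\end{equation}
\end{lem}

\begin{proof}
The vector $z=y+f'c'$ satisfies $z\cdot z=1+f'^2$, $c\cdot z=f$ and $c''\cdot z=f''$. Hence \eqref{eq:causal}, with $v=c$ and $w=c''$, gives \eqref{eq:ode}. It follows that $(2\arctan f')'\ge1/f$, whence $\int ds/f\le2\pi$.

It also follows that $(1+f'^2)/f$ is nondecreasing in $|s|$, so $1+f'^2\ge f/m$. Integrating gives the first bound in \eqref{eq:tail}. The integral in the second is at most $\pi-2\arctan\sqrt{R-1}\le\pi/\sqrt R$.
\end{proof}

Taking $y\in\Sigma$, we obtain
\begin{equation}\label{eq:proper}
\cosh d(x,x')\ge1+\tfrac14d_\Sigma(x,x')^2\qquad(x,x'\in\Sigma),
\end{equation}
where $d_\Sigma$ is the intrinsic distance. So $\Sigma$ is properly embedded. Each function $x\mapsto x\cdot y$ is proper on $\Sigma$ and has positive definite Hessian. Hence $\Sigma\cong\R^k$, and its normal exponential map is a diffeomorphism.

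By the Gauss equation, the sectional curvature of $\Sigma$ on an orthonormal pair $v,w$ is at most $-1+\frac14|A(v,v)+A(w,w)|^2$. By minimality, this is at most $-1$ if $k=2$, and at most $-3/4$ if $k=3$. In particular, \emph{$\Sigma$ is Gromov hyperbolic when $k\le3$}.

\subsection{The distance function}

Let $\rho=d(\cdot,\Sigma)$. Consider a point $y=\exp_x(\rho\eta)\notin\Sigma$, where $\eta$ is a unit normal vector whose shape operator $A_\eta$ has eigenvalues $\lambda_i\in[-1,1]$. Let $H_y$ be the parallel translate of $T_x\Sigma$ to $y$.

By the usual tube formulas, $\Hess\rho$ has the eigenvalues
\[
\mu_i=\frac{\tanh\rho-\lambda_i}{1-\lambda_i\tanh\rho}\le1
\]
on $H_y$, the eigenvalue $0$ on $\nabla\rho$, and the eigenvalue $\coth\rho>1$ on the remaining directions. Since $\sum\lambda_i=0$,
\[
\sum_i\mu_i=\sum_i\frac{(1-\lambda_i^2)\tanh\rho}{1-\lambda_i\tanh\rho}\ge0.
\]
The function $\Phi=e^{2\rho}$ has Hessian $2\Phi(\Hess\rho+2\,d\rho^2)$. Therefore, for every $k$-plane $P$ at $y$,
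\begin{equation}\label{eq:Phi}
\tr_P\Hess\Phi\ge0,\quad\text{with equality only if $P=H_y$ and $A_\eta^2=\mathrm{Id}$.}
\end{equation}

\section{Curves in the light cone}\label{sec:cone}

\subsection{Limit curves}

\begin{definition}
A \emph{limit curve} is a map $X:I\to\R^{n,1}$, defined on a nonempty open interval and satisfying $X\cdot o\ge1$, that is a locally uniform limit of curves $X_j(s)=c_j(m_js)/m_j$. Here $m_j\to\infty$, and each $c_j$ is a geodesic of the image of $\Sigma$ under an isometry of $\HH^n$.
\end{definition}

A limit curve lies in the future light cone. For $y\in\HH^n$ we write
\[
X=f_y\,(y+\theta_y),\qquad f_y=X\cdot y.
\]
Thus $\theta_y(s)$ is the unit vector at $y$ pointing to the ideal point $[X(s)]$.

By Lemma \ref{lem:ode}, each $f_y$ is convex, satisfies the second inequality in \eqref{eq:ode} in the sense of distributions, and has $\int_Ids/f_y\le2\pi$. By convexity, $X$ has one-sided derivatives everywhere, and $X_j'\to X'$ wherever $X$ is differentiable. So the one-sided derivatives are unit spacelike vectors orthogonal to $X$, and the increments of $X'$ are future causal.

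A jump of $X'$ is causal and orthogonal to the null vector $X$, so it is a multiple of $X$. It follows that \emph{$\theta_y$ is differentiable everywhere, with speed $1/f_y$}. Since its length is finite, $[X(s)]$ has limits $\xi_-$ and $\xi_+$ at the two ends of $I$. We let $Z$ be the closure of $[X(I)]$ in $\partial_\infty\HH^n$.

\begin{lem}\label{lem:closing}
Let $X$ be a limit curve or a complete geodesic of $\Sigma$. If both ends of $X$ converge to the same ideal point $\xi$, then $X$ is defined on all of $\R$, and $X''$ is a constant nonzero null vector.
\end{lem}

\begin{proof}
Let $N$ be a future null vector representing $\xi$, and put $\varphi=X\cdot N$. Then $\sqrt\varphi$ is convex, because $N$ is a limit of positive multiples of points of $\HH^n$. In a suitable half-space model with $\xi=\infty$, the curve ($X$ itself, or $[X]$) has Euclidean speed $1/\varphi$.

If $\varphi$ were not constant, we would have $\varphi\ge\kappa(1+s^2)$ near one end, for some $\kappa>0$. That end would have finite Euclidean length, and so could not converge to $\xi$. Hence $\varphi$ is constant. It is nonzero because $X'$ is spacelike.

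The increments of $X'$ are now causal and orthogonal to $N$, so they are multiples of $N$. Thus $X(s)=X_0+se+b(s)N$, with $e$ a unit spacelike vector orthogonal to $N$. As $X\cdot X$ is constant, $b$ is a quadratic polynomial with $b''=1/\varphi$. Such a curve tends to $\xi$ only as $s\to\pm\infty$.
\end{proof}

A complete geodesic of $\Sigma$ with constant $c''$ is a horocycle of $\HH^n$. We call it a \emph{horocycle of $\Sigma$}.

\subsection{A barrier}

Let $X$ be a limit curve, and let $\ell$ be an affine function of $s$ that is positive somewhere on $I$. For $p\ge2$ define
\[
F_\ell(y)=-\frac1p\log\int_{I\cap\{\ell>0\}}\ell(s)^{2p-2}f_y(s)^{-p}\,ds.
\]
The proof of the next lemma starts from a Sturm comparison of the kind used in Nehari-type injectivity criteria for curves \cite{CG04}.

\begin{lem}\label{lem:barrier}
If $p$ is a sufficiently large absolute constant, then $F_\ell$ is smooth on $\HH^n$, and every tangent plane $P$ of dimension at least $2$ satisfies
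\[
\tr_P\Hess F_\ell\ge\frac1{2p}-6(p+1)\,\bigl|dF_\ell|_P\bigr|.
\]
\end{lem}

\begin{proof}
Fix $y$, and write $f=f_y$, $\theta=\theta_y$ and $q=\sqrt f$. On $I\cap\{\ell>0\}$ we use the arclength $\sigma$ of $\theta$, so that $d\sigma=ds/f$. Put $\psi=\ell/q$. The integrand defining $F_\ell$ is then $\psi^{2p-2}d\sigma$. Since $\psi_\sigma=\ell'q-\ell q'$, inequality \eqref{eq:ode} gives
\begin{equation}\label{eq:sturm}
\psi_{\sigma\sigma}+\tfrac14\psi\le0
\end{equation}
in the sense of distributions. So $\psi$ is positive and concave on a bounded interval, and it extends continuously to the closure. In particular, the integral is finite. Derivatives of $f_y$ with respect to $y$ are bounded by multiples of $f_y$, so we may differentiate under the integral sign.

Let $\E$ denote the mean for the probability measure proportional to $\psi^{2p-2}d\sigma$, and put $\bar\theta=\E\theta$. From $\nabla f=-f\theta$ and $\Hess f=fh$ we get
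\begin{equation}\label{eq:hess}
\nabla F_\ell=-\bar\theta,\qquad\Hess F_\ell=h-(p+1)\,\E[\theta\otimes\theta]+p\,\bar\theta\otimes\bar\theta.
\end{equation}

\emph{Step 1: comparison with a model.} Place $\sigma=0$ at a maximum point of $\psi$ on the closed interval. By \eqref{eq:sturm}, the function $\psi_\sigma\cos\frac\sigma2+\frac12\psi\sin\frac\sigma2$ is nonincreasing for $0<\sigma<\pi$, and it is nonpositive at $0^+$. The situation for $\sigma<0$ is symmetric. Hence $\psi/\cos\frac\sigma2$ is nonincreasing in $|\sigma|$ on each side, and the open interval lies in $(-\pi,\pi)$.

Let $\nu$ be the probability measure on $[0,\pi]$ proportional to $\cos^{2p-2}(\sigma/2)\,d\sigma$. We have shown that the law of $|\sigma|$ has a nonincreasing density with respect to $\nu$. Therefore
\begin{equation}\label{eq:dom}
\E\,\chi(|\sigma|)\le\int\chi\,d\nu\qquad\text{for every nondecreasing function }\chi.
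\end{equation}
Under $\nu$, the variable $\sin^2(\sigma/2)$ has the Beta distribution with parameters $\frac12$ and $p-\frac12$. So the $\nu$-means of $1-\cos\sigma$, $(1-\cos\sigma)^2$ and $\sin^2\sigma$ are, respectively,
\[
\frac1p,\qquad\frac3{p(p+1)},\qquad\frac{2p-1}{p(p+1)}.
\]
Moreover, $\nu(\sigma>\pi/2)$ is exponentially small in $p$.

Let $\theta_0$ be the value of $\theta$ at $\sigma=0$. Write $\theta=a\theta_0+b$ with $b\perp\theta_0$, and let $\bar a,\bar b$ be the means of $a,b$. We have $1\ge a\ge\cos\sigma$ and $|b|\le\sin\min(|\sigma|,\pi/2)$. By \eqref{eq:dom},
\begin{equation}\label{eq:moments}
\bar a\ge1-\frac1p,\qquad\operatorname{Var}a\le\frac3{p^2},\qquad(p+1)\,\E|b|^2\le2-\frac1p+O(p^{-2}),
\end{equation}
with an absolute implied constant.

\emph{Step 2: the trace.} Let $\Pi$ be the orthogonal projection onto $\bar\theta^\perp$. Since $\bar a\,\Pi\theta_0=-\Pi\bar b$,
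\[
\Pi\theta=-\frac{a-\bar a}{\bar a}\,\Pi\bar b+\Pi(b-\bar b).
\]
The triangle inequality in $L^2$ and the Cauchy--Schwarz inequality give
\[
\E|\Pi\theta|^2\le\Bigl(\frac{\sqrt{\operatorname{Var}a}}{\bar a}\,|\bar b|+\sqrt{\E|b|^2-|\bar b|^2}\Bigr)^2\le\Bigl(1+\frac{\operatorname{Var}a}{\bar a^2}\Bigr)\E|b|^2.
\]
By \eqref{eq:moments}, it follows that $(p+1)\E|\Pi\theta|^2\le2-\frac1{2p}$ for large $p$.

Finally, denote projection onto $P$ by a superscript. Then $|\theta^P|\le|\Pi\theta|+|\bar\theta^P|/|\bar\theta|$. Both terms on the right are at most $1$, and $|\bar\theta|\ge\frac12$. Hence $|\theta^P|^2\le|\Pi\theta|^2+6|\bar\theta^P|$. Substituting in \eqref{eq:hess} proves the lemma.
\end{proof}

We fix such a $p$. The standard argument of Omori and Yau now gives a maximum principle that needs no control at infinity beyond boundedness.

\begin{cor}\label{cor:max}
Let $W$ be $k$-minimal with $k\ge2$, and let $U\subset\HH^n$ be open. If $F_\ell$ is bounded above on $W\cap\overline U$, then
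\[
\sup_{W\cap\overline U}F_\ell=\sup_{W\cap\partial U}F_\ell,
\]
where $\sup\emptyset=-\infty$.
\end{cor}

\begin{proof}
The function $r(y)=\log(y\cdot o)\ge0$ is proper, with $|dr|\le1$ and $\Hess r\le h$. So $F_\ell-\epsilon r$ attains its maximum on $W\cap\overline U$, if this set is nonempty. At a maximum point in $U$ there would be a $k$-plane $P$ with $|dF_\ell|_P|\le\epsilon$ and $\tr_P\Hess F_\ell\le k\epsilon$. For small $\epsilon$, Lemma \ref{lem:barrier} excludes this. Now let $\epsilon\to0$.
\end{proof}

\subsection{Only circles span}

\begin{pro}\label{pro:circle}
Let $X$ be a limit curve, and suppose that $\Cal(Z)$ contains a nonempty $k$-minimal set $W$, with $k\ge2$. Then $I=\R$ and $X''$ is a constant null vector. Moreover, $Z$ is a round circle, $k=2$, and $W$ is the totally geodesic plane $\Cal(Z)$.
\end{pro}

\begin{proof}
It suffices to prove that $\xi_-=\xi_+$. Indeed, Lemma \ref{lem:closing} then shows that $X$ is a parabola. So $Z$ is a round circle, and Lemma \ref{lem:sets}(2) applies.

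Suppose that $\xi_-\ne\xi_+$. Seen from a point $y\in\Cal(Z)$, the set $Z$ lies in no open hemisphere. Therefore
\begin{equation}\label{eq:pi}
\int_I\frac{ds}{f_y}\ge\pi\qquad(y\in W).
\end{equation}
Choose a hyperplane $Q$ strictly separating $\xi_-$ from $\xi_+$. Let $U_\pm$ be the open half-space on the side of $\xi_\pm$. In the ball model centered at $o$ we have $f_o/f_y=(1-|y|^2)/|y-\theta_o|^2$. This ratio is uniformly bounded when $y\in\overline{U_\pm}$ and $\theta_o$ is near $\xi_\mp$. Since $\int_Ids/f_o<\infty$, there is an interval $[a,b]\subset I$ such that
\begin{equation}\label{eq:ends}
\int_{s<a}\frac{ds}{f_y}\le1\quad(y\in\overline{U_+}),\qquad\int_{s>b}\frac{ds}{f_y}\le1\quad(y\in\overline{U_-}).
\end{equation}

Take $\ell(s)=1+\epsilon(s-a)$ with $0<\epsilon\le1$. For $J\subset I\cap[a,\infty)$, H\"older's inequality gives
\[
\Bigl(\int_J\frac{ds}{f_y}\Bigr)^p\le e^{-pF_\ell(y)}\Bigl(\int_J\ell^{-2}ds\Bigr)^{p-1}.
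\]
We apply this twice. In both cases the left side is at least $1$, by \eqref{eq:pi} and \eqref{eq:ends}.
\begin{itemize}
\item For $y\in W\cap\overline{U_+}$ and $J=I\cap[a,\infty)$, we get $F_\ell(y)\le(1-\frac1p)\log\frac1\epsilon$.
\item For $y\in W\cap Q$ and $J=[a,b]$, we get $F_\ell(y)\le C:=(1-\frac1p)\log(b-a)$.
\end{itemize}
Corollary \ref{cor:max} gives $F_\ell\le C$ on $W\cap\overline{U_+}$, and $C$ does not depend on $\epsilon$. Let $\epsilon\to0$. By dominated convergence, the function $F_1$ associated with $\ell\equiv1$ satisfies $F_1\le C$ on $W\cap\overline{U_+}$.

The same argument with $\ell(s)=1+\epsilon(b-s)$ applies on $\overline{U_-}$. So $F_1$ is bounded above on $W$. Corollary \ref{cor:max} with $U=\HH^n$ now shows that $W$ is empty, a contradiction.
\end{proof}

\section{Uniqueness}\label{sec:unique}

\subsection{Competitors at bounded distance}

\begin{pro}\label{pro:bounded}
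If $\rho$ is bounded on a nonempty $k$-minimal set $W$, then $W=\Sigma$.
\end{pro}

\begin{proof}
By Lemma \ref{lem:sets}(2), it suffices to exclude the case $D:=\sup_W\rho>0$. As in \cite{HLS}, we move a maximizing sequence to $o$ by isometries. Along a subsequence, the images of $W$ converge to a $k$-minimal set. The images of $\Sigma$ converge smoothly to a complete connected minimal submanifold of weakly small curvature. By \eqref{eq:proper}, they also converge in the local Hausdorff sense. We may therefore assume that the set $Y=W\cap\{\rho=D\}$ is nonempty. By \eqref{eq:Phi},
\begin{equation}\label{eq:invol}
A_\eta^2=\mathrm{Id}\qquad\text{for every unit normal $\eta$ with }\exp(D\eta)\in Y.
\end{equation}

We claim that if $\chi$ is smooth and $\chi|_Y$ has a local maximum at $y$, then $d\chi$ vanishes on $H_y$. Otherwise, for large $a$, the function $G=e^{a\chi}-d(\cdot,y)^4$ satisfies $\tr_{H_y}\Hess G>0$, and $G|_Y$ has a strict local maximum at $y$. As $b\to\infty$, the functions $(G+b\Phi)|_W$ then have local maxima at points tending to $y$. At these points there are $k$-planes $P_b$ with
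\[
\tr_{P_b}\Hess G+b\tr_{P_b}\Hess\Phi\le0.
\]
By \eqref{eq:Phi}, this forces $P_b\to H_y$ and $\tr_{H_y}\Hess G\le0$, a contradiction. The claim follows.

Bony's theorem \cite{Bon69} says that a closed set is invariant under the flow of any Lipschitz vector field orthogonal to all of its exterior normals. By the claim, $Y$ is invariant under the flow of every smooth section of $H$. Equivalently, the condition $\exp(D\eta)\in Y$ is preserved by parallel transport in the normal bundle of $\Sigma$.

Transport such a vector $\eta$ along the geodesic with initial velocity $w$, and differentiate \eqref{eq:invol}. We find that $(\nabla_wA)_\eta$ anticommutes with $A_\eta$. The trilinear form $\langle\nabla A,\eta\rangle$ is symmetric by the Codazzi equation, so it vanishes whenever two of its arguments lie in the same eigenspace of $A_\eta$. There are only two eigenspaces, so it vanishes identically.

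Now differentiate $\tr A_\eta^2=k$ twice, and sum over an orthonormal basis of vectors $w$. This gives $\langle(\Delta A)_\eta,A_\eta\rangle=0$. On the other hand, for an orthonormal normal basis $(\eta_i)$, Simons' identity \cite{Sim68} reads
\[
\langle(\Delta A)_\eta,A_\eta\rangle=-k|A_\eta|^2-\sum_i\langle A_\eta,A_{\eta_i}\rangle^2-\sum_i\bigl|[A_\eta,A_{\eta_i}]\bigr|^2\le-k^2.
\]
This is a contradiction.
\end{proof}

\subsection{The view from a distant point}

In this subsection and the next, we assume that $\Sigma$ is Gromov hyperbolic. Put
\[
u(y)=\cosh\rho(y)=\min_{x\in\Sigma}x\cdot y,\qquad K_R(y)=\{x\in\Sigma:\ x\cdot y\le R\,u(y)\}.
\]
The set $K_R(y)$ is compact and convex in $\Sigma$.

\emph{Visual} lengths and distances are measured after radial projection to the unit sphere of $T_y\HH^n$. Assume $u(y)\ge2$. A geodesic $c$ of $\Sigma$ then has visual speed at most $1/\sinh d(c,y)\le2/(c\cdot y)$. Applying \eqref{eq:tail} to the geodesics issuing from the point of $\Sigma$ nearest to $y$, we find that
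\begin{equation}\label{eq:visual}
\text{every point of $\Sigma$ is within visual distance $2\pi/\sqrt R$ of $K_R(y)$.}
\end{equation}
By a \emph{diameter} of $K_R(y)$ we mean a longest geodesic segment contained in it.

\begin{lem}\label{lem:tripod}
Fix $R$. As $u(y)\to\infty$, the set $K_R(y)$ lies within intrinsic distance $o(u(y))$ of each of its diameters.
\end{lem}

\begin{proof}
Otherwise there are $\epsilon>0$, points $y_j$ with $u_j=u(y_j)\to\infty$, and points of $K_R(y_j)$ at distance at least $2\epsilon u_j$ from a diameter. Such a point and the diameter form a geodesic triangle in $K_R(y_j)$.

By hyperbolicity, this triangle maps onto its comparison tripod with fibers of uniformly bounded diameter. The leg opposite the longest side is the shortest one, and it has length at least $2\epsilon u_j-O(1)$. So all three legs are longer than $\epsilon u_j$.

Parametrize each side so that $0$ corresponds to the center of the tripod. Move $y_j$ to $o$ and rescale by $u_j$. The three rescaled sides satisfy $1\le X_j\cdot o\le R$ on $(-\epsilon,\epsilon)$. By convexity, they subconverge to limit curves.

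The visual projections of these three curves agree in pairs along the legs. Let $v_1,v_2,v_3$ be the initial velocities of the three projected legs; they are nonzero. Each projection is differentiable at $0$, so $v_1=-v_2$, $v_2=-v_3$ and $v_3=-v_1$. This is impossible.
\end{proof}

\begin{pro}\label{pro:far}
Let $W$ be a $k$-minimal set with $\partial_\infty W\subset\Lambda$, on which $u$ is unbounded. Then $k=2$. Moreover, there is a constant $C$ with the following property. To each $y\in W$ with $u(y)$ large, one can associate a number $m\in[u(y),Cu(y)]$, a geodesic segment $c$ of $\Sigma$ whose domain contains $[-m,m]$, and a point $y'\in W$ with $d(y,y')\le1$, so that as $u(y)\to\infty$:
\begin{enumerate}
\item[(a)] for each fixed $R$, the set $K_R(y)$ lies within intrinsic distance $o(m)$ of $c$;
\item[(b)] the minimum of $c\cdot y$ equals $m$ and is attained at $0$;
\item[(c)] $c(ms)\cdot y'=\bigl(2+\frac18s^2+o(1)\bigr)m$, uniformly for $|s|\le1$;
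\item[(d)] $\langle c'(-m),c'(m)\rangle=1+o(1)$.
\end{enumerate}
\end{pro}

\begin{proof}
It suffices to find such data, with an absolute constant $C$, along a subsequence of any sequence $y_j\in W$ with $u_j=u(y_j)\to\infty$. Move $y_j$ to $o$, and denote the images of $\Sigma,\Lambda,W$ by $\Sigma_j,\Lambda_j,W_j$. By Lemma \ref{lem:sets}, we have $o\in W_j\subset\Cal(\Lambda_j)$.

Let $R_j\to\infty$ slowly enough. By Lemma \ref{lem:tripod}, the set $K_{R_j}$ then lies within distance $o(u_j)$ of one of its diameters $c_j$. By \eqref{eq:visual}, all of $\Sigma_j$, and hence $\Lambda_j$, lies within visual distance $o(1)$ of $c_j$. Put $m_j=\min c_j\cdot o\ge u_j$, and parametrize $c_j$ so that the minimum is attained at $0$. This gives (a) and (b).

Next we bound $m_j$. Let $x_j$ be the point of $\Sigma_j$ nearest to $o$. Since $o\in\Cal(\Lambda_j)$, some point of $\Lambda_j$ is at visual distance at least $\pi/2$ from $x_j$. By \eqref{eq:visual}, for an absolute constant $R_0$, some $z_j\in K_{R_0}$ is at visual distance at least $1$ from $x_j$. By \eqref{eq:tail}, the intrinsic distance from $x_j$ to $z_j$ is at most $2\sqrt{R_0}\,u_j$. Both points are within $o(u_j)$ of $c_j$. So $c_j$ has a subsegment of length at most $3\sqrt{R_0}\,u_j$ and of visual length at least $\frac12$. Its visual speed is at most $2/m_j$, whence $m_j\le12\sqrt{R_0}\,u_j$.

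Now let $X_j(s)=c_j(m_js)/m_j$. By \eqref{eq:tail}, the intervals $\{X_j\cdot o\le R\}$ lie in $[-2\sqrt R,2\sqrt R]$. Pass to a subsequence along which they converge for each positive integer $R$, and let $I$ be the interior of the union of the limits. The visual projection of $X_j$ is $2$-Lipschitz. Each component of $\{X_j\cdot o\ge R\}$ has visual length at most $2\pi/\sqrt R$.

If $I$ were empty, these facts would imply that the visual diameter of $c_j$, and hence that of $\Lambda_j$, tends to $0$. This contradicts $o\in\Cal(\Lambda_j)$. So $I\ne\emptyset$, and by convexity $X_j$ subconverges on $I$ to a limit curve $X$. The same facts show that all accumulation points of the sets $\Lambda_j$ lie in $Z$.

A subsequence of $W_j$ therefore converges to a $k$-minimal set $W_\infty$ with $o\in W_\infty\subset\Cal(Z)$. By Proposition \ref{pro:circle}, we have $k=2$, $I=\R$, $W_\infty=\Cal(Z)$ and
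\[
X(s)=X_0+se+\tfrac12s^2N.
\]
Here $X_0$ and $N$ are null, $X_0\cdot N=1$, and $e$ is a unit vector orthogonal to both. Since $X_j'\to X'$, property (d) follows.

The point $o$ lies in the span of $X_0,e,N$, and $X\cdot o$ attains its minimum $1$ at $0$. Hence $o=N+\frac12X_0$. The point $o'=2N+\frac14X_0$ belongs to $W_\infty$, lies at distance $\log2$ from $o$, and satisfies $X(s)\cdot o'=2+\frac18s^2$. Choosing $y_j'\in W_j$ with $y_j'\to o'$ gives (c).
\end{proof}

\subsection{Horocycles}

\begin{pro}\label{pro:horo}
Under the hypotheses of Proposition \ref{pro:far}, the surface $\Sigma$ has a horocycle.
\end{pro}

\begin{proof}
Start from $y_0\in W$ with $u(y_0)$ large, and put $y_{i+1}=y_i'$. Let $m_i$ and $c_i$ be the data associated with $y_i$. We show inductively that $m_{i+1}\ge\frac32m_i$. This keeps all the values $u(y_i)$ large, and all the error terms below as small as we wish.

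Since $\log u$ is $1$-Lipschitz, and by (c),
\[
\frac{m_i}{3C}\le u(y_{i+1})\le3m_i.
\]
By (c) again, $c_i([-m_i,m_i])\subset K_{9C}(y_{i+1})$. By (a), this segment lies within distance $o(m_i)$ of $c_{i+1}$.

The curvature of $\Sigma$ is at most $-1$, and $c_{i+1}$ is a convex subset. So the function $\varphi(s)=\sinh d_\Sigma(c_i(s),c_{i+1})$ satisfies $\varphi''\ge\varphi$ weakly. Comparison with a multiple of $\cosh s$ gives
\begin{equation}\label{eq:close}
d_\Sigma(c_i(s),c_{i+1})\le e^{-m_i/4}\qquad\text{for }|s|\le m_i/2.
\end{equation}
Thus a subsegment of $c_{i+1}$ is uniformly $o(1)$-close to $c_i([-m_i/2,m_i/2])$. The function $x\mapsto\log(x\cdot y_{i+1})$ is $1$-Lipschitz, so the expansion (c) holds along this subsegment too. By convexity and (b), we conclude that $m_{i+1}=(2+o(1))m_i$ and $d_\Sigma(c_i(0),c_{i+1}(0))=o(m_i)$. In particular,
\[
m_{i+1}\ge\tfrac32m_i,\qquad d_\Sigma(c_i(0),c_{i+1}(0))\le\tfrac1{10}m_i.
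\]

Let $x_0=c_0(0)$, and let $x_{i+1}$ be the point of $c_{i+1}$ nearest to $x_i$. Note that $1+\frac12m_i+\frac1{10}m_i\le\frac12m_{i+1}$. By induction and \eqref{eq:close}, we get $d_\Sigma(x_i,c_i(0))\le m_i/2$ and $d_\Sigma(x_i,x_{i+1})\le e^{-m_i/4}$. So the points $x_i$ converge. The segments $c_i([-m_i,m_i])$, based at $x_i$, then subconverge to a complete geodesic $c$ of $\Sigma$.

For $s<t$, the vector $T=c_i'(t)-c_i'(s)$ is an integral of future causal vectors. Hence $T\cdot T=2\langle c_i'(s),c_i'(t)\rangle-2$ does not decrease when $[s,t]$ is enlarged. By (d), every increment of $c'$ is therefore null. This forces $c''=a(s)N$ for a fixed null vector $N$. Since $c'\cdot c''=0$ and $c\cdot c''=1$, both $c\cdot N$ and $a$ are constant.
\end{proof}

\begin{lem}\label{lem:jordan}
If $k=2$ and $\Lambda$ is a Jordan curve, then $\Sigma$ has no horocycle.
\end{lem}

\begin{proof}
We first show that $\Sigma$ has at most countably many horocycles. Suppose that distinct horocycles $c_i$ converge to a horocycle $c$. Parametrize them so that $c_i(0)$ lies on the geodesic normal to $c$ at $c(0)$. After normalization, the differences $c_i-c$ subconverge to a nonzero normal Jacobi field $J$ along $c$. They are quadratic polynomials with values in $\R^{n,1}$, so $\langle J,J\rangle$ is a polynomial. But in curvature at most $-1$, the length of $J$ grows exponentially in at least one direction. So the horocycles form a discrete, hence countable, set of geodesics.

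Let $S^1$ be the ideal boundary of the Hadamard surface $\Sigma$, viewed as the set of rays from a point $x$. By \eqref{eq:tail} with $y=x$, these rays converge in $\overline{\HH^n}$, uniformly in the direction. This defines a continuous map $\beta:S^1\to\Lambda$. By Lemma \ref{lem:closing}, two distinct points have the same image if and only if the geodesic joining them is a horocycle. Hence $\beta$ identifies only countably many pairs.

Suppose that $\beta(a)=\beta(b)$ with $a\ne b$. Take four arcs with disjoint interiors, one on each side of $a$ and one on each side of $b$. The map $\beta$ is constant on none of them. So each of the four images contains a one-sided neighborhood of $\beta(a)$ in the circle $\Lambda$. Two of the images then share an interval, and $\beta$ identifies uncountably many pairs. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

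Let $W$ be a nonempty $k$-minimal set with $\partial_\infty W\subset\Lambda$. We claim that $\rho$ is bounded on $W$. In case (iv), this follows from Lemma \ref{lem:sets}(1). In the other cases $\Sigma$ is Gromov hyperbolic. The claim then follows from Proposition \ref{pro:far} in cases (ii) and (iii), and from Proposition \ref{pro:horo} and Lemma \ref{lem:jordan} in case (i). By Proposition \ref{pro:bounded}, $W=\Sigma$.

Finally, let $\Omega\subset\Sigma$ be a compact smooth domain, and let $T$ be a compactly supported area-minimizing current with boundary $\partial\Omega$. Suppose that the support of $T$ is not contained in $\Sigma$. Then, for small $\epsilon>0$, the function $\Phi(y)+\epsilon\,y\cdot o$ attains its maximum over this support at a point outside $\Sigma$. Near that point $T$ is stationary. By \eqref{eq:Phi}, the Hessian has positive trace on every $k$-plane, which contradicts the maximum principle. So $T$ is supported in $\Sigma$, and $T=\Omega$ by the constancy theorem. Thus $\Sigma$ is area-minimizing. \qed

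\section{Optimality of the hypotheses}\label{sec:sharp}

Our examples belong to the family of helicoidal minimal surfaces studied by Ripoll \cite{Rip89}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
In cylindrical coordinates about a geodesic, the metric of $\HH^3$ is $dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\vartheta^2$. For $\tau>0$, consider the Killing field $V=\partial_\vartheta+\tau\partial_t$. Its orbits in $\{r>0\}$ are labeled by $r$ and by $\omega=t-\tau\vartheta\in\R/2\pi\tau\mathbb Z$. Invariant minimal surfaces correspond to geodesics of the metric
\[
|V|^2dr^2+J^2d\omega^2,\qquad\text{where }|V|^2=\sinh^2r+\tau^2\cosh^2r,\quad J=\sinh r\cosh r.
\]
By Clairaut's relation, the geodesic whose lowest point is $(r,\omega)=(a,0)$ is given by
\[
\omega=\pm\int_a^r\frac{J(a)\,|V|}{J\sqrt{J^2-J(a)^2}}\,dr.
\]
Let $\omega_\infty(a,\tau)$ be the value of the integral at $r=\infty$. It is continuous in $\tau\in[0,1]$, positive at $\tau=0$, and $O(e^{-a})$ as $a\to\infty$. So for each large $a$ there is $\tau\in(0,1)$ with $\omega_\infty(a,\tau)=\pi\tau/2$.

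For this $\tau$, the geodesic is properly embedded in the orbit space, so it generates a properly embedded minimal disk $\Sigma$. Use the coordinate $z=e^{t+i\vartheta}$ at infinity. Then $\partial_\infty\Sigma$ is the image of $i\R\cup\{\infty\}$ under the quasiconformal map $z\mapsto z|z|^{i/\tau}$, so it is a quasicircle. The half-turn $z\mapsto-z$ preserves this curve. It shifts $\omega$ by $\pi\tau$, so it moves the unique orbit of $\Sigma$ on which $r=a$. It therefore takes $\Sigma$ to a different minimal disk with the same asymptotic boundary.

It remains to bound the principal curvatures $\pm\lambda$ of $\Sigma$, where $\lambda\ge0$. Evaluating the Hopf differential on $V$ gives a holomorphic function that is constant along orbits, and hence constant. So $\lambda|V|^2$ is constant, and $\lambda$ is largest where $r=a$. Along that orbit, $\Sigma$ is tangent to the tube $\{r=a\}$, so the two shape operators agree on $V$. The principal curvatures of the tube are $\tanh a$ and $\coth a$. Therefore $\lambda\le\coth a$, which tends to $1$ as $a\to\infty$.
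\end{proof}

\begin{rem}\label{rem:catenoid}
Consider the catenoid invariant under a parabolic group \cite{dCD83}. The same argument, with a horosphere in place of the tube, shows that it has weakly small curvature. Its asymptotic boundary is a pair of tangent circles, which also spans a pair of disjoint planes. So the hypothesis on $\Lambda$ in Theorem \ref{thm:general}(i) cannot be omitted.
\end{rem}

\section{A continuous family of minimal disks}\label{sec:family}

We now prove Theorem \ref{thm:family}. By a \emph{fiber} of a quasi-Fuchsian manifold we mean a closed embedded surface whose inclusion is a homotopy equivalence. A minimal surface with principal curvatures $\pm\lambda$ has Jacobi operator $L=-\Delta+2-2\lambda^2$. We use two known results:
\begin{itemize}
\item a quasi-Fuchsian manifold has only finitely many stable minimal fibers \cite{And83};
\item for some $g$, there is a manifold in $\QF_g$ with at least two stable minimal fibers \cite{And83,HW15}.
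\end{itemize}
We fix any genus $g$ as in the second statement.

\subsection{Two nearby closed minimal surfaces}

The next two lemmas are known; see \cite[Theorem 1.6]{GLV21} for the first. The second is Uhlenbeck's deformation \cite[Theorem 4.4]{Uhl83}, which was used in \cite{CHLV25} to produce unstable fibers. We include the short proofs.

\begin{lem}\label{lem:degenerate}
Some $M_0\in\QF_g$ contains a minimal fiber $S$ whose Jacobi operator has lowest eigenvalue $0$.
\end{lem}

\begin{proof}
A stable minimal fiber lies in the convex core. Its area is at most $4\pi(g-1)$ by the Gauss--Bonnet theorem, and its curvature is uniformly bounded \cite{Sch83}. So stable minimal fibers in a convergent sequence of quasi-Fuchsian manifolds subconverge smoothly. The limit covers an embedded surface, and it does so with degree one because it is a homotopy equivalence.

Suppose that all stable minimal fibers were strictly stable. By this compactness and the implicit function theorem, their number would be locally constant on the connected space $\QF_g$. But this number is $1$ for a Fuchsian manifold, and at least $2$ for some other manifold.
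\end{proof}

Fix such $M_0$ and $S$. Let $\phi>0$ satisfy $L\phi=0$ and $\int_S\phi^2=1$. All integrals below are taken with respect to the induced metric $g_0$ of $S$.

\begin{lem}\label{lem:deform}
There are $M_s\in\QF_g$ and minimal fibers $S_s\subset M_s$, defined for small $|s|$ and converging smoothly to $(M_0,S)$ as $s\to0$, such that the lowest eigenvalue of the Jacobi operator of $S_s$ has the sign of $s$.
\end{lem}

\begin{proof}
Let $A$ be the second fundamental form of $S$. For a function $w$ and a constant $t$, the tensor $tA$ is traceless and Codazzi for the metric $e^{2w}g_0$. The Gauss equation for this pair is
\[
-\Delta w+e^{2w}-1+\lambda^2(t^2e^{-2w}-1)=0.
\]
Its linearization at $(w,t)=(0,1)$ is $L\dot w+2\lambda^2\dot t$. We have $\lambda\not\equiv0$, since $L$ has a kernel, and so $\int\lambda^2\phi>0$. Hence the linearization is onto, with kernel spanned by $(\phi,0)$. We obtain a curve of solutions $(w_s,t_s)$ with this initial velocity.

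By the fundamental theorem of surface theory, these solutions define equivariant minimal immersions into $\HH^3$. Their holonomies are quasi-Fuchsian for small $|s|$, since this condition is open. The second variation of the resulting fiber $S_s$ is
\[
Q_s(v)=\int_S|\nabla v|^2+\bigl(2e^{2w_s}-2t_s^2\lambda^2e^{-2w_s}\bigr)v^2.
\]
At $s=0$, its lowest eigenvalue with respect to $\int v^2$ vanishes and has derivative $\int(4+4\lambda^2)\phi^3>0$.
\end{proof}

Identify a tubular neighborhood of $S$ with $S\times[-r,r]$ by normal coordinates. For $M$ near $M_0$, we regard it as a subset of $M$, with a metric depending smoothly on $M$. Let $\mathcal H_M(v)$ be the $L^2(g_0)$-gradient of the area of the graph of $v$. This is a quasilinear elliptic operator whose zeros are the minimal graphs. Its linearization $L_{M,v}$ is formally self-adjoint, and $L_{M_0,0}=L$. Fix $\alpha\in(0,1)$.

\begin{lem}\label{lem:two}
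For every $\delta>0$, every neighborhood of $M_0$ contains a nonempty open set of manifolds $M$ for which $\mathcal H_M(v)=0$ has two solutions $v_-<v_+$ with $\|v_\pm\|_{C^{2,\alpha}}<\delta$.
\end{lem}

\begin{proof}
By the implicit function theorem, for $(M,\tau)$ near $(M_0,0)$ there are a unique small function $v=v(M,\tau)$ and a number $\gamma=\gamma(M,\tau)$ with
\[
\int_Sv\phi=\tau,\qquad\mathcal H_M(v)=\gamma\phi.
\]
We have $\partial_\tau v(M_0,0)=\phi$. So we may restrict to a product neighborhood on which $\partial_\tau v>0$ and $\|v\|_{C^{2,\alpha}}<\delta$. It then suffices to find an open set of $M$ for which $\gamma(M,\cdot)$ has two zeros.

Differentiating gives $L_{M,v}\,\partial_\tau v=(\partial_\tau\gamma)\phi$. Pair this identity with the positive first eigenfunction of $L_{M,v}$. We see that, at a zero of $\gamma$, the derivative $\partial_\tau\gamma$ has the sign of the lowest eigenvalue of the corresponding minimal fiber.

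In particular, $\gamma(M_0,\cdot)$ vanishes identically on no interval, since $M_0$ would otherwise have infinitely many stable minimal fibers. Choose $\tau_+>0$ with $\gamma(M_0,\tau_+)\ne0$. Then choose a small $s\ne0$ whose sign is opposite to that of $\gamma(M_0,\tau_+)$.

The fiber $S_s$ of Lemma \ref{lem:deform} corresponds to a zero $\tau_s<\tau_+$ of $\gamma(M_s,\cdot)$, at which the derivative has the sign of $s$. So $\gamma(M_s,\cdot)$ has the sign of $-s$ just to the left of $\tau_s$, the sign of $s$ just to the right, and the sign of $-s$ at $\tau_+$. These two changes of sign persist for all $M$ near $M_s$.
\end{proof}

\subsection{Interpolating in the universal cover}

We lift all functions and operators to the universal cover $\widetilde S\cong\R^2$. H\"older norms on subsets of $\widetilde S$ are the uniformly local ones.

\begin{lem}\label{lem:comparison}
There are $\delta_0>0$ and a function $\Psi>0$ on $\widetilde S$ such that the following holds for all $M$ close to $M_0$. If $w$ is defined on a domain of $\widetilde S$ and $\|w\|_{C^{2,\alpha}}\le\delta_0$, then $L_{M,w}\Psi>0$ on that domain.
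\end{lem}

\begin{proof}
The curvature of $\widetilde S$ is at most $-1$, so $\int|\nabla z|^2\ge\frac14\int z^2$ for compactly supported $z$. (The positivity of this constant reflects non-amenability; see Brooks \cite{Bro81}.) The function $\phi$ lies between two positive constants. So there is $\mu>0$ such that
\[
\int_{\widetilde S}zLz=\int_{\widetilde S}\phi^2\,|\nabla(z/\phi)|^2\ge\mu\int_{\widetilde S}z^2
\]
for all compactly supported $z$.

A nonnegative Schr\"odinger operator on a complete noncompact manifold has a positive solution \cite[Theorem 1]{FS80}. Hence there is $\Psi>0$ with $L\Psi=\mu\Psi$. By the Harnack and Schauder estimates, $|\nabla\Psi|+|\nabla^2\Psi|\le C\Psi$ on all of $\widetilde S$. If $\delta_0$ is small and $M$ is close to $M_0$, the coefficients of $L_{M,w}$ are uniformly close to those of $L$. Then $L_{M,w}\Psi\ge\frac\mu2\Psi$.
\end{proof}

Let $w_0,w_1$ be two solutions of $\mathcal H_M(w)=0$ of norm at most $\delta_0$. Their difference satisfies the linear equation
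\begin{equation}\label{eq:linear}
\mathcal L(w_1-w_0)=0,\qquad\mathcal L=\int_0^1L_{M,(1-t)w_0+tw_1}\,dt.
\end{equation}
The operator $\mathcal L$ is uniformly elliptic, its coefficients are uniformly bounded in $C^\alpha$, and $\mathcal L\Psi>0$. Having a positive supersolution, $\mathcal L$ and $L_{M,w}$ satisfy the maximum principle on every bounded smooth domain, however large. In particular, their Dirichlet problems are uniquely solvable.

\begin{pro}\label{pro:foliation}
There is $\delta>0$ such that the following holds for all $M$ close to $M_0$. Let $v_-<v_+$ be solutions of $\mathcal H_M(v)=0$ on $S$ with $\|v_\pm\|_{C^{2,\alpha}}<\delta$. Fix $x_0\in\widetilde S$, and put $a_\pm=v_\pm(x_0)$. Then there are solutions $w^a$ on $\widetilde S$, for $a\in[a_-,a_+]$, with $w^{a_\pm}=v_\pm$ and $\|w^a\|_{C^{2,\alpha}}\le\delta_0$. On each compact set $K$ they satisfy
\begin{equation}\label{eq:harnack}
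C_K^{-1}(b-a)\le w^b-w^a\le C_K(b-a)\qquad(a<b)
\end{equation}
for some constant $C_K>0$.
\end{pro}

\begin{proof}
Let $D_j$ be the disk of radius $j\ge1$ about $x_0$, for the hyperbolic metric conformal to $g_0$. The boundaries of these disks are uniformly smooth. So the Schauder estimates for \eqref{eq:linear} hold up to the boundary of $D_j$, with constants independent of $j$. For $t\in[0,1]$, consider the problem
\[
\mathcal H_M(w)=0\ \text{ in }D_j,\qquad w=(1-t)v_-+tv_+\ \text{ on }\partial D_j,\qquad\|w\|_{C^{2,\alpha}}\le\delta_0.
\]
By the maximum principle, a solution is unique and satisfies $v_-\le w\le v_+$. The Schauder estimate for $w-v_-$ then gives
\[
\|w-v_-\|_{C^{2,\alpha}(\overline{D_j})}\le C\|v_+-v_-\|_{C^{2,\alpha}}\le2C\delta.
\]
Choose $\delta$, independently of $j$, so that $(2C+1)\delta\le\delta_0/2$. Then every solution has norm at most $\delta_0/2$.

The set of $t$ for which the problem is solvable is therefore open, by the implicit function theorem. It is closed by the Arzel\`a--Ascoli theorem, and it contains $0$. So the problem is solvable for every $t\in[0,1]$.

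The solutions depend continuously on $t$ and run from $v_-$ to $v_+$. By the strong maximum principle, they are strictly increasing in $t$. We may thus relabel them as $w_j^a$, where $a=w_j^a(x_0)\in[a_-,a_+]$.

For $a<b$, the function $w_j^b-w_j^a$ is a positive solution of an equation \eqref{eq:linear}, and its value at $x_0$ is $b-a$. By Harnack's inequality, it satisfies \eqref{eq:harnack} for all large $j$, with $C_K$ independent of $j$, $a$ and $b$. Hence the functions $(x,a)\mapsto w_j^a(x)$ subconverge locally uniformly, and in $C^2_{\mathrm{loc}}$ for each $a$. The limit has all the required properties.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Take $\delta$ and a neighborhood of $M_0$ as in Proposition \ref{pro:foliation}. Let $\mathcal U$ be the open set given by Lemma \ref{lem:two}, and let $M=\HH^3/\Gamma\in\mathcal U$. The preimage in $\HH^3$ of $S\times[-r,r]\subset M$ is a properly embedded copy of $\widetilde S\times[-r,r]$. By \eqref{eq:harnack}, the map
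\[
\widetilde S\times[a_-,a_+]\to\HH^3,\qquad(x,a)\mapsto(x,w^a(x)),
\]
is a locally bi-Lipschitz homeomorphism onto the closed region between the lifted graphs of $v_-$ and $v_+$.

The graph of each $w^a$ is a properly embedded minimal disk, smooth by elliptic regularity. It lies at finite Hausdorff distance from an orbit of $\Gamma$, so its asymptotic boundary is the limit set of $\Gamma$. Its second variation is the quadratic form of $L_{M,w^a}$. This form is nonnegative on compactly supported functions, because $\Psi$ is a positive supersolution by Lemma \ref{lem:comparison}. Hence each disk is stable.
\end{proof}

\end{document}
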